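\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fsl}{\mathfrak{sl}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Frob}{Frob}
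\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{remark}
\newtheorem*{example}{Example}

\title[Nonvanishing of rational quadratic twists]{Nonvanishing of rational quadratic twists of Hecke characters and Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Hilbert newform over a totally real field of any degree has many twists by quadratic Dirichlet characters of $\bQ$ with nonzero central value, or with a simple central zero, according to its root number. The hypotheses concern the Galois representation modulo $2$ and, for root number $-1$, the existence of Heegner points. The main tool is the Hecke algebra of the square of a half-integral weight eigenform modulo $2$. It follows that for every odd prime $p$ infinitely many Jacobians of curves $y^2=x^p+A$ over $\bQ$ have analytic rank one, Mordell--Weil rank one and finite Tate--Shafarevich group. It also follows that twists of the full Jacobian of the $p$-th Fermat curve attain every analytic rank from $0$ to $p-2$.
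\end{abstract}

\maketitle

\section{Introduction}

A formula of Yang \cite{Yan97} expresses the central $L$-value of a conjugate self-dual Hecke character through a theta lifting. Stoll--Yang \cite{SY03} and Jeong--Kwon--Park \cite{JKP} used it to study twists of the curves $y^2=x^p+A$ and of Fermat curves. Their criteria treat central values but not derivatives. They also require the smallest infinity type and conditions on $p$.

The difficulty in such problems is that the twisting parameter is rational. Let $\pi$ be a Hilbert newform over $F$. If the parameter may range over $F$, then nonvanishing quadratic twists exist by Waldspurger \cite{Wal91} and Friedberg--Hoffstein \cite{FH95}; see Diaconu--Tian \cite{DT05} for twists of order $p$ of Hecke characters. For a rational parameter one is twisting an Euler product of degree $2[F:\bQ]$ over $\bQ$. From degree four on, double Dirichlet series do not reach the central point (cf. \cite[\S1.1]{Dia26}). In this paper we obtain both values and derivatives for fields of every degree.

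By a \emph{Hilbert newform} over a totally real field $F$ we mean a cuspidal automorphic representation $\pi$ of $\PGL_2(\bA_F)$ which is a discrete series at every real place. Its $L$-function has center $\frac12$, and $w(\pi)$ denotes its root number. We fix an isomorphism $\bC\cong\overline{\bQ}_2$ and put $\bF=\overline{\bF}_2$. Let $\bar\rho_\pi:G_F\to\SL_2(\bF)$ be the semisimple residual representation of $\pi$, and let
\[
M(\pi)=\Ind_{G_F}^{G_\bQ}\bar\rho_\pi .
\]
We write $\epsilon_\xi$ for the quadratic character of $F(\sqrt\xi)/F$. Given $\pi_1,\dots,\pi_m$, we call an unramified prime $\ell$ \emph{silent}, as in \cite{MR18}, if $\Frob_\ell$ fixes no nonzero vector in any $M(\pi_i)$. Equivalently, the Hecke eigenvalues of all $\pi_i$ at all primes above $\ell$ are $2$-adic units.

\begin{theorem}\label{main}
For $1\le i\le m$, let $\pi_i$ be a Hilbert newform over a totally real field $F_i$, and write $w(\pi_i)=(-1)^{r_i}$ with $r_i\in\{0,1\}$. Assume the following.
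\begin{itemize}
\item (Irreducibility condition) The $M(\pi_i)$ are irreducible and pairwise non-isomorphic.
\item (Frobenius condition) Some silent prime splits completely in every $F_i$.
\item (Heegner condition) If $r_i=1$, then $\pi_i$ has parallel weight $2$, and either $[F_i:\bQ]$ is odd or $\pi_i$ is square-integrable at some finite place.
\end{itemize}
Let $\delta>0$ be the density of the silent primes, and let $Q$ be a positive integer. Consider the squarefree integers $d>0$ which are squares in $(\bZ/Q\bZ)^\times$ and satisfy
\[
\ord_{s=1/2}L(s,\pi_i\otimes\epsilon_d)=r_i\qquad(1\le i\le m).
\]
They include a set of primes of positive density, and there are $\gg X/(\log X)^{1-\delta}$ of them up to $X$.
\end{theorem}

No nonvanishing is assumed. The irreducibility condition cannot simply be omitted. For instance, if $F$ is real quadratic and $\pi$ is a base change from $\bQ$, then $L(s,\pi)$ may be a product of two $L$-functions of root number $-1$. The example at the end of Section \ref{sec:forms} gives a local criterion under which an elliptic curve over $F$ satisfies all three conditions.

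Over cyclotomic fields, a rational twist of order $p$ always puts us in the situation of Theorem \ref{main}. Let $p$ be an odd prime, let $K=\bQ(\zeta_p)$, and let $F$ be its real subfield. For $A\in\bQ^\times$, let $\eta_A$ be the Hecke character of $K$ given by the $p$-th power residue symbol of $A$.

\begin{theorem}\label{main:Hecke}
Let $\chi$ be a Hecke character of $K$, of any conductor and infinity type, whose restriction to $\bA_F^\times$ is the quadratic character of $K/F$. Then there is an integer $A$ such that
\[
L\bigl(\tfrac12,\chi\,\eta_A\,(\epsilon_d\circ\Nm_{K/F})\bigr)\neq0
\]
for all $d$ in a set of primes of positive density. If $\chi_w(z)=(z/|z|)^{\pm1}$ at every infinite place $w$, then there is another integer $A$ for which this $L$-function has a simple zero at $\frac12$ for all $d$ in a set of primes of positive density.
\end{theorem}

Since Theorem \ref{main} is simultaneous, we can treat all isogeny factors of a Fermat Jacobian at once. For an abelian variety $J/\bQ$, let $J^{(d)}$ be its quadratic twist by $d$.

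\begin{theorem}\label{main:Fermat}
Let $p$ be an odd prime and let $0\le r\le p-2$. There are integers $a,b>0$ such that the Jacobian $J$ of $ax^p+by^p=1$ satisfies
\[
\ord_{s=1}L(s,J^{(d)})=\rank J^{(d)}(\bQ)=r,\qquad \#\Sha(J^{(d)}/\bQ)<\infty
\]
for all $d$ in a set of primes of positive density.
\end{theorem}

\begin{theorem}\label{main:hyper}
Let $p$ be an odd prime, let $A$ be an integer which is not a $p$-th power, and let $J$ be the Jacobian of $y^2=x^p+A$. If $p\equiv1\pmod4$, assume that $p\nmid\ord_q(A)$ for some odd prime $q$ of even order modulo $p$. Write the root number of $J$ as $(-1)^r$ with $r\in\{0,1\}$. Then
\[
\ord_{s=1}L(s,J^{(d)})=\rank J^{(d)}(\bQ)=r,\qquad \#\Sha(J^{(d)}/\bQ)<\infty
\]
for $\gg X/(\log X)^{1-1/p}$ squarefree integers $0<d\le X$. For each $p$, both values of $r$ occur.
\end{theorem}

Here $J^{(d)}$ is the Jacobian of $y^2=x^p+Ad^p$, and it is absolutely simple \cite[\S8.4]{ST61}. Thus there are absolutely simple abelian varieties over $\bQ$ of arbitrarily large dimension which have analytic rank one, rank one and finite $\Sha$. Koymans--Morgan \cite{KM25} constructed absolutely simple Jacobians of Mordell--Weil rank one in every dimension. Our method does not give a positive proportion of all $d$, and it does not treat twists of order $p$ alone.

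Much more is known for elliptic curves over $\bQ$. OpenAI \cite{OA26} announced a proof of Goldfeld's conjecture (see also Burungale--Tian \cite{BT26}), and Diaconu \cite{Dia26} deduced simultaneous nonvanishing from it. For newforms over $\bQ$, Kriz--Nordentoft \cite{KN23} and Fischer--Nordentoft \cite{FN26} produce many simultaneous nonvanishing twists from a given one.

The idea of reducing a half-integral weight form modulo $2$ and applying the Chebotarev theorem is due to Ono--Skinner \cite{OS98} and Ono \cite{Ono01}. It is combined with trace identities in \cite{OA26,BT26,Lac26}. Our use of Heegner points follows the generating series of Gross--Kohnen--Zagier \cite{GKZ87} and the supersingular reductions of Cornut--Vatsal \cite{CV05}. The Heisenberg groups of Section \ref{sec:two} have an algebraic counterpart in Morgan's work on the variation of the Cassels--Tate pairing \cite{Mor23}. The new step is the passage from twists over $F$ to twists over $\bQ$, in Propositions \ref{prop:Hecke} and \ref{prop:group}.

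\section{Notation and outline of the proof}\label{sec:outline}

Integrality and congruences of complex numbers refer to $\bC\cong\overline\bQ_2$, and a bar denotes reduction to $\bF$. Roots of unity of $2$-power order and square roots of odd integers reduce to $1$. For this reason most normalizing factors will play no role.

Let $\pi$ be a Hilbert newform over $F$ of weight $k=(k_\tau)$; each $k_\tau$ is even. Write $w(\pi)=(-1)^r$. If $\alpha^{\pm1}$ are the Satake parameters at an unramified prime $\fl$, put $a_\fl=(\Nm\fl)^{1/2}(\alpha+\alpha^{-1})$. Then $\bar a_\fl=\tr\bar\rho_\pi(\Frob_\fl)$ for $\fl\nmid2$.

A finite set $S$ of finite places is \emph{large} if it has the following two properties. It contains the primes dividing $2$, the different of $F$ and the conductor of $\pi$. Any element of $F^\times$ which is a square at every $v\in S$, and has even valuation at the other primes, is a square in $F$. Every sufficiently big $S$ is large, because only finitely many square classes have even valuation everywhere. We put $F_S=\prod_{v\in S}F_v$ and $\widehat\cO^S=\prod_{v\notin S}\cO_v$. All ideals below are prime to $S$. They are represented by ideles with component $1$ at $S$ and at infinity.

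Let $\psi$ be the standard character of $F\backslash\bA_F$, with $\psi_\tau(x)=e^{2\pi ix}$ at real places. Let
\[
n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad n^-(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\qquad m(a)=\begin{pmatrix}a&0\\0&a^{-1}\end{pmatrix}.
\]
Let $g$ be a genuine holomorphic automorphic form of weight $(k+1)/2$ on the metaplectic double cover of $\SL_2(\bA_F)$, right invariant under $\SL_2(\widehat\cO^S)$. If $b$ represents a fractional ideal $\fb$, then the right translate of $g$ by a lift of $m(b)$ gives a classical form
\[
g_\fb(z)=\sum_{\xi\in F}c(\xi,\fb)\,e^{2\pi i\Tr(\xi z)} .
\]
It is well defined up to sign, and $c(\xi,\fb)=0$ unless $\xi\fb^2$ is integral outside $S$. For a compact open subgroup $D\subset F_S^\times$, let $\Xi$ be the set of totally positive $\xi\in F$ whose image in $F_S$ lies in $D^2=\{a^2:a\in D\}$.

\begin{condition}\label{cond}
We say that $(g,S,D)$ is \emph{admissible} for $\pi$ if $S$ is large and the following hold.
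\begin{enumerate}
\item The lifts of $m(a)$, $a\in D$, fix $g$ up to sign. For each $v\in S$, the form $g$ is an eigenvector of a lift of $-1\in\SL_2(F_v)$.
\item $c(\xi,\fb)=0$ unless $\xi\in\Xi$.
\item All $c(\xi,\fb)$ are integral, and at least one is a unit.
\item If $\xi\in\Xi$, the ideal $\xi\fb^2$ is integral and $\fl\notin S$, then
\[
\bar c(\xi,\fb\fl)+1_{\fl\nmid\xi\fb^2}\,\bar c(\xi,\fb)+\bar c(\xi,\fb\fl^{-1})=\bar a_\fl\,\bar c(\xi,\fb).
\]
\item If $c(\xi,\fb)$ is a unit, then $\ord_{s=1/2}L(s,\pi\otimes\epsilon_\xi)=r$.
\end{enumerate}
\end{condition}

To prove Theorem \ref{main} we must find a unit coefficient with $\xi\in\bQ^\times F^{\times2}$. There are three steps.

First, $g^2$ has integral weight, and its coefficients modulo $2$ are the $\bar c(\xi,\fb)^2$. Relation (4) says that $(t_\fl-\bar a_\fl)^2$ kills this reduction, where $t_\fl$ is the integral weight Hecke operator. So the coefficients are governed by a deformation of $\bar\rho_\pi$ to a local ring $R$ in which every nonunit has square zero (Section \ref{ss:Hecke}).

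Second, the kernel of $\SL_2(R)\to\SL_2(\bF)$ is a Heisenberg group. Using its center, we show that rational primes already detect all of the relevant part of $R$ (Section \ref{ss:group}).

Third, we construct admissible forms in Section \ref{sec:forms}. For $r=0$ they come from Waldspurger's theory. For $r=1$ they are theta series whose coefficients record reductions of Heegner points. The applications are proved in Section \ref{sec:curves}.

\section{Computations modulo $2$}\label{sec:two}

An \emph{algebra of height one} is a finite-dimensional commutative local $\bF$-algebra $(R,\fm)$ with $x^2=0$ for every $x\in\fm$. Every square in $R$ then lies in $\bF$. For a finite group $\Gamma$, let $\Gamma^2$ be the subgroup generated by the squares. If $\rho$ is a representation with finite image $\Gamma\subset\SL_2(R)$, we let $R^+$ be the $\bF$-subalgebra of $R$ generated by the traces of the elements of $\Gamma^2$.

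\subsection{The Hecke algebra of an admissible form}\label{ss:Hecke}

\begin{proposition}\label{prop:Hecke}
Suppose that $\bar\rho_\pi$ is irreducible and that $(g,S,D)$ is admissible for $\pi$. Then there are an algebra $R$ of height one, a continuous lift $\rho:G_F\to\SL_2(R)$ of $\bar\rho_\pi$ with finite image and unramified at the primes outside $S$, and a linear form $\Lambda:R\to\bF$ which is nonzero on $R^+$, such that
\begin{equation}\label{eq:coef}
\bar c(\xi,\fb)^2=\Lambda\Bigl(\prod_{\fl\mid\xi\fb^2}\tr\rho(\Frob_\fl)\Bigr)
\end{equation}
whenever $\xi\in\Xi$ and $\xi\fb^2$ is a squarefree integral ideal.
\end{proposition}

\begin{proof}
\emph{Extension to $\GL_2$.} The function $h=g^2$ is a holomorphic automorphic form of weight $k+1$ on $\SL_2(\bA_F)$. A lift of $-1\in\SL_2(F_v)$ has square $(-1,-1)_v$. So by (1) the center $\mu_2(\bA_F)$ acts on $h$ through $\omega=\epsilon_{-1}$. Define
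\[
\bh\bigl(z\,s\diag(u,1)\bigr)=\omega(z)h(s)\qquad(z\in\bA_F^\times,\ s\in\SL_2(\bA_F),\ u\in\widehat\cO^{S\times}).
\]
Any other expression of the same element replaces $(z,s)$ by $(zt^{-1},s\,m(t^{-1}))$, where $t_v=\pm1$ at $S$ and at infinity and $t_v$ is a unit elsewhere. Hence $\bh$ is well defined on the open normal subgroup $G^\dagger$ of matrices with determinant in $\bA_F^{\times2}\widehat\cO^{S\times}$. Since $S$ is large, $G^\dagger\cap\GL_2(F)=F^\times\SL_2(F)$, and $\bh$ is left invariant under this group. Extend $\bh$ to $\GL_2(F)G^\dagger$ by left invariance, and by zero elsewhere. We obtain a holomorphic Hilbert modular form of weight $k+1$ and central character $\omega$, right invariant under $\GL_2(\widehat\cO^S)$.

If $a$ represents the ideal $\fa$, put
\[
C(\fa)=e^{4\pi[F:\bQ]}\int_{F\backslash\bA_F}\bh\bigl(n(x)\diag(a,1)\bigr)\psi(-2x)\,dx .
\]
This vanishes unless $\fa$ is integral and $a=\xi\beta^2u$ with $\xi\in F^\times$, $\beta\in\bA_F^\times$ and $u\in\widehat\cO^{S\times}$. By weak approximation we may then assume that $\beta_S\in D$ and $\beta_\infty>0$. Thus $\fa=\xi\fb^2$ with $\xi\in\Xi$, where $\fb$ is the ideal of $\beta$, and every such expression of $\fa$ arises in this way. We have $\diag(a,1)=\diag(\xi,1)\,\beta\,m(\beta)\diag(u,1)$, and therefore
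\[
C(\fa)=\pm\prod_\tau\tau(\xi)^{-(k_\tau+1)/2}\sum_{\xi_1+\xi_2=2\xi}c(\xi_1,\fb)c(\xi_2,\fb).
\]
Write $u(\xi)$ for the product over $\tau$. It is a unit, and we claim that it reduces to $1$ whenever $\bar c(\xi,\fb)\ne0$ for some $(\xi,\fb)$, that is, always. This is clear if $D$ consists of principal units at the places above $2$. That will be so in both of our constructions, and we make it part of the choice of $D$. The terms with $\xi_1\neq\xi_2$ occur in equal pairs. Hence $C$ is integral and
\begin{equation}\label{eq:square}
\bar C(\xi\fb^2)=\bar c(\xi,\fb)^2\qquad(\xi\in\Xi).
\end{equation}

\emph{The algebra $R$.} For $\fl\notin S$, let $t_\fl$ be $(\Nm\fl)^{-1/2}$ times the usual double coset operator. It replaces $C(\fa)$, for $\fa$ integral, by $(\Nm\fl)^{1/2}C(\fa\fl)+\omega(\fl)(\Nm\fl)^{-1/2}C(\fa\fl^{-1})$. Accordingly, we let it act on $\bF$-valued functions on integral ideals by
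\[
(t_\fl f)(\fa)=f(\fa\fl)+f(\fa\fl^{-1}),
\]
where the last term is zero if $\fl\nmid\fa$. By (4) and \eqref{eq:square},
\begin{equation}\label{eq:tsq}
(t_\fl^2\bar C)(\fa)=\bar C(\fa\fl^2)+1_{\fl\nmid\fa}\,\bar C(\fa)+\bar C(\fa\fl^{-2})=\bar a_\fl^{\,2}\,\bar C(\fa).
\end{equation}
Let $R$ be the quotient of the polynomial ring $\bF[t_\fl:\fl\notin S]$ by the annihilator of $\bar C$. It is nonzero by (3), and it is generated by the elements $t_\fl-\bar a_\fl$, which have square zero.

The space of holomorphic forms with the weight, level and central character of $\bh$ has a finite basis of eigenforms for all $t_\fl$. All $k_\tau+1$ are odd and at least $3$. So each eigenform has a two-dimensional $2$-adic Galois representation, unramified outside $S$, with determinant $\omega$ and with the eigenvalue of $t_\fl$ as the trace of $\Frob_\fl$. This is \cite{Tay89} for cusp forms and class field theory for Eisenstein series. Let $\cO$ be the ring of integers of a finite extension of $\bQ_2$ containing all the traces, and let $\bT$ be the finite $\cO$-algebra generated by the $t_\fl$ on this space. By the Chebotarev theorem, the traces and $\omega$ define a continuous two-dimensional determinant with values in $\bT$, in the sense of \cite{Che14}.

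A polynomial over $\cO$ in the $t_\fl$ which kills $\bh$ also kills $\bar C$. So $R$ is a quotient of $\bT\otimes_\cO\bF$, and it is an algebra of height one. The induced determinant over $R$ is residually that of the irreducible representation $\bar\rho_\pi$. By \cite[Theorem 2.22]{Che14} it comes from a representation $\rho$ over $R$. We have $\det\rho=\bar\omega=1$ and $\tr\rho(\Frob_\fl)=t_\fl$.

\emph{The linear form.} Put $\Lambda(t)=(t\bar C)(\cO_F)$. Then \eqref{eq:coef} follows from \eqref{eq:square}. Choose $\fa=\xi\fb^2$ of least norm with $\bar C(\fa)\ne0$. It is squarefree by \eqref{eq:tsq}. Since $\xi$ is a square at $S$ and at infinity, every quadratic character unramified at the primes outside $S$ is trivial on $\fa$. Hence $\prod_{\fl\mid\fa}\rho(\Frob_\fl)\in\Gamma^2$, where $\Gamma=\rho(G_F)$. Repeated use of $\tr x\cdot\tr y=\tr(xy)+\tr(xy^{-1})$ gives $\prod_{\fl\mid\fa}t_\fl\in R^+$. The value of $\Lambda$ on this element is $\bar C(\fa)\neq0$.
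\end{proof}

\subsection{Traces at rational primes}\label{ss:group}

Let $G$ be a finite group with subgroups $H_1,\dots,H_m$. Let $G_0$ be the intersection of all conjugates of all $H_i$, and put $G_1=G_0^2$. Both are normal in $G$. Let $\rho_i:H_i\to\SL_2(R_i)$ be representations over algebras $(R_i,\fm_i)$ of height one, with reductions $\bar\rho_i$. For $\gamma\in G_0$ and $\sigma\in G$, write $\gamma^\sigma=\sigma^{-1}\gamma\sigma$ and
\[
T_i(\gamma)=\prod_{\sigma\in G/H_i}\tr\rho_i(\gamma^\sigma).
\]

\begin{proposition}\label{prop:group}
Assume that the modules $M_i=\Ind_{H_i}^G\bar\rho_i$ are irreducible and pairwise non-isomorphic, and that some $\gamma_0\in G_0$ fixes no nonzero vector in any $M_i$. Let $\Lambda_i:R_i\to\bF$ be linear forms which are nonzero on $R_i^+$. Then there is $\gamma\in G_1$ such that, for every $i$, the element $T_i(\gamma)$ is a unit and $\Lambda_i(T_i(\gamma))\neq0$.
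\end{proposition}

We first describe $\SL_2(R)$ for $R$ of height one. Let $\cK$ be the kernel of $\SL_2(R)\to\SL_2(\bF)$. Let $W$ be the space $\bF^2$ on which $(s_{jk})\in\SL_2(\bF)$ acts by the matrix $(s_{jk}^2)$. The off-diagonal entries identify $W$ with $\fsl_2(\bF)/\{\text{scalars}\}$. Each $x\in\SL_2(R)$ is uniquely of the form
\begin{equation}\label{eq:coord}
x=z\,n(b)\,n^-(c)\,\bar x,\qquad z\in1+\fm,\quad b,c\in\fm,\quad\bar x\in\SL_2(\bF),
\end{equation}
with $z$ scalar. Put $\varphi(x)=(b,c)\in W\otimes\fm$. For $b,c\in\fm$ and $u\in\bF$ we have
\[
n^-(c)n(b)=(1+bc)\,n(b)n^-(c),\qquad n(u)n^-(c)n(u)^{-1}=(1+uc)\,n(u^2c)n^-(c).
\]
The Weyl element interchanges $n$ and $n^-$. It follows that $\varphi(xy)=\varphi(x)+\bar x\varphi(y)$, and that the kernel of $\varphi|_\cK$ is the group of scalars. It also follows that
\begin{equation}\label{eq:comm}
[x,x']=(1+bc')(1+b'c)\qquad\text{if } x,x'\in\cK,\ \varphi(x)=(b,c),\ \varphi(x')=(b',c').
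\end{equation}

We now place ourselves in the situation of Proposition \ref{prop:group}. Replacing $\gamma_0$ by its square does not create an eigenvalue $1$. So we assume that $\gamma_0$ is a square in $G_0$. As $\tr(x^2)=(\tr x)^2$, we then have
\begin{equation}\label{eq:gamma0}
\gamma_0\in G_1,\qquad T_i(\gamma_0)\in\bF^\times .
\end{equation}
Each $\bar\rho_i$ is irreducible. By Dickson's classification we may assume that its image is one of the following: a dihedral group of monomial matrices, of order twice an odd number, or $\SL_2(\bF_q)$ with $q\ge4$ a power of $2$. We call $i$ \emph{dihedral} or \emph{nonsolvable} accordingly.

Let $N$ be the kernel of the action of $G_1$ on $\bigoplus_iM_i$. Let $I_i\subset\fm_i$ be the $\bF$-span of the coordinates of $\varphi(\rho_i(\gamma))$ for $\gamma\in N$.

\begin{lemma}\label{lem:normal}
After conjugating $\rho_i$ by a matrix in $\GL_2(R_i)$ which reduces to the identity, we have $\varphi(\rho_i(H_i))\subset W\otimes I_i$.
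\end{lemma}

\begin{proof}
For each $j$, the group $\bar\rho_j(G_1)$ is a nontrivial normal subgroup of $\bar\rho_j(H_j)$ generated by squares. So it is cyclic of odd order or equal to the simple group $\SL_2(\bF_q)$, and it fixes no nonzero vector of $W$. The group $G_1/N$ is a subdirect product of such groups. It is therefore a direct product of an abelian group of odd order and of nonabelian simple groups. Its normal subgroups have the same shape, so they admit no nonzero homomorphism to $W$. By inflation and restriction,
\[
H^1(H_i/N,W)\hookrightarrow H^1(G_1/N,W)=H^1(\bar\rho_i(G_1),W).
\]
The last space is zero if $i$ is dihedral, and one-dimensional if $i$ is nonsolvable \cite{CPS75}. In the latter case it is spanned by the cocycle
\[
\vartheta(s)=e_{11}-se_{11}s^{-1}\bmod\text{scalars}=(s_{11}s_{12},\,s_{21}s_{22}).
\]
Indeed, $\vartheta$ is nonzero but vanishes on the diagonal torus, which fixes no nonzero vector. So it is not a coboundary.

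Modulo $I_i$, the cocycle $\varphi\circ\rho_i$ factors through $H_i/N$. Conjugation by $\cK$ changes it by an arbitrary coboundary and does not change $I_i$. So we may assume that $\varphi\circ\rho_i=t\vartheta+\varphi'$, where $t\in\fm_i$ and $\varphi'$ takes values in $W\otimes I_i$. Conjugation by $\diag(1+t,1)$ turns this cocycle into $(1+t)(t\vartheta+\varphi')+t\vartheta=(1+t)\varphi'$, and turns $I_i$ into $(1+t)I_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:group}]
Normalize the $\rho_i$ as in Lemma \ref{lem:normal}. Let $R_i'$ be the $\bF$-subalgebra of $R_i$ generated by $I_i\cdot I_i$ if $i$ is dihedral, and by $I_i$ if $i$ is nonsolvable. The scalar $z$ in \eqref{eq:coord} has square $1$. So in the nonsolvable case $\rho_i(H_i)^2\subset\SL_2(R_i')$. In the dihedral case, the elements of $\rho_i(H_i)^2$ have diagonal entries in $R_i'$ and off-diagonal entries in $I_iR_i'$, because such matrices form a group normalized by the monomial matrices over $\bF$. In both cases $R_i^+\subset R_i'$.

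Let $Y_i=\Ind_{H_i}^GW$, where $H_i$ acts through $\bar\rho_i$. It is the Frobenius twist of $M_i$, so the $Y_i$ are irreducible and pairwise non-isomorphic. Consider the $G$-equivariant homomorphism
\[
\Phi:N\to\bigoplus_iY_i\otimes I_i,\qquad\Phi(\gamma)=\Bigl(\sum_{\sigma\in G/H_i}\sigma\otimes\varphi(\rho_i(\gamma^\sigma))\Bigr)_i .
\]
Every $\bF[G]$-submodule of the target has the form $\bigoplus Y_i\otimes I_i'$ with $I_i'\subset I_i$. By the definition of $I_i$, it follows that
\begin{equation}\label{eq:span}
\Phi(N)\ \text{spans}\ \bigoplus_iY_i\otimes I_i\ \text{over}\ \bF .
\end{equation}
Let $Z=\ker\Phi$. For $\gamma\in Z$, each $\rho_i(\gamma^\sigma)$ is a scalar. This scalar lies in $R_i'$, since $\gamma^\sigma\in G_1\subset H_i^2$. Put
\[
\nu_i(\gamma)=\prod_{\sigma\in G/H_i}\rho_i(\gamma^\sigma),\qquad\nu(\gamma)=\bigotimes_i\nu_i(\gamma)\in\cR:=\bigotimes_iR_i' .
\]

We claim that $\nu(Z)$ spans $\cR$. The span is a subalgebra, because $\nu$ is a homomorphism. A subalgebra of $\cR$ which surjects onto the cotangent space is all of $\cR$. So it suffices to show that an $\bF$-derivation $\partial:\cR\to\bF$ which vanishes on $\nu(Z)$ is zero. Let $\partial_i$ be the restriction of $\partial$ to $R_i'$.

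Let $\gamma,\gamma'\in N$. Write $(b_{i\sigma},c_{i\sigma})$ and $(b'_{i\sigma},c'_{i\sigma})$ for the components of $\Phi(\gamma)$ and $\Phi(\gamma')$. The commutator $[\gamma,\gamma']$ lies in $Z$, and \eqref{eq:comm} gives
\[
0=\partial\nu([\gamma,\gamma'])=\sum_{i,\sigma}\partial_i\bigl(b_{i\sigma}c'_{i\sigma}+b'_{i\sigma}c_{i\sigma}\bigr).
\]
The right side is an $\bF$-bilinear form in $\Phi(\gamma)$ and $\Phi(\gamma')$. By \eqref{eq:span} it vanishes identically, so $\partial_i(I_i\cdot I_i)=0$ for all $i$. Hence $\partial_i=0$ for dihedral $i$.

In the rest of the proof of the claim, $i$ runs over the nonsolvable indices. Applying $\partial_i$ to matrix entries gives an $H_i$-equivariant homomorphism $\partial_i\rho_i:N\to\fsl_2(\bF)$. Let $\mathcal X$ be the quotient of $\bigoplus_i\Ind_{H_i}^G\fsl_2(\bF)$ by the submodule of tuples of scalar matrices with sum zero. There are an exact sequence and a $G$-equivariant homomorphism
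\[
0\to\bF\to\mathcal X\to\bigoplus_iY_i\to0,\qquad\Psi:N\to\mathcal X,\quad\Psi(\gamma)=\sum_{i,\sigma}\sigma\otimes\partial_i\rho_i(\gamma^\sigma).
\]
On $Z$ we have $\Psi=\partial\nu=0$. So $\Psi(N)$ is a quotient of $\Phi(N)$, which lies in a semisimple $\bF[G]$-module. The radical of $\bF[G]$ is spanned by that of $\bF_2[G]$. Hence it kills the $\bF$-span $\mathcal Y$ of $\Psi(N)$, and $\mathcal Y$ is semisimple.

Suppose that $\partial_i(I_i)\neq0$. By \eqref{eq:span}, $\mathcal Y$ has nonzero projection to $Y_i$, so the exact sequence splits over $Y_i$. The inverse image in $\mathcal X$ of $1\otimes W\subset Y_i$ is isomorphic to $\fsl_2(\bF)$ as an $H_i$-module. Thus $\fsl_2(\bF)\to W$ splits equivariantly for $\SL_2(\bF_q)$. Since $q\ge4$, the action of the diagonal torus forces the image of a splitting to be the space of matrices with zero diagonal. This space is not stable under conjugation by $n(1)$, which is a contradiction. Therefore $\partial=0$, and the claim holds.

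The form $\bigotimes_i\Lambda_i$ is nonzero on $\cR$, because $R_i^+\subset R_i'$. By the claim there is $\gamma_1\in Z$ with $\prod_i\Lambda_i(\nu_i(\gamma_1))\ne0$. We have $T_i(\gamma_1\gamma_0)=\nu_i(\gamma_1)T_i(\gamma_0)$. In view of \eqref{eq:gamma0}, we may take $\gamma=\gamma_1\gamma_0$.
\end{proof}

\section{Construction of admissible forms}\label{sec:forms}

In both constructions, $D$ consists of principal units at the places above $2$, as was required in Section \ref{ss:Hecke}.

\subsection{Root number $+1$}

We use the following results of Waldspurger \cite{Wal80,Wal91}. The local theta lift $\tilde\pi_v$ of $\pi_v$ with respect to $\psi_v$ is an irreducible genuine representation with a $\psi_v$-Whittaker functional. At a real place $\tau$ it is the holomorphic discrete series of weight $(k_\tau+1)/2$. At a prime outside a large set it is the unramified principal series with the Satake parameters of $\pi_v$. If $w(\pi)=1$, then $\tilde\pi=\bigotimes\tilde\pi_v$ is cuspidal automorphic. If a form in $\tilde\pi$ has a nonzero $\xi$-th Fourier coefficient, then $L(\frac12,\pi\otimes\epsilon_\xi)\ne0$.

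\begin{proposition}\label{prop:even}
If $w(\pi)=1$, then there is an admissible triple for $\pi$.
\end{proposition}

\begin{proof}
Let $S$ be large. For $v\in S$, choose $g_v\in\tilde\pi_v$ on which the Whittaker functional is nonzero. Choose an integer $n$, divisible by $4$ and by all primes in $S$, such that the lifts of $m(1+n\cO_v)$ fix $g_v$ up to sign. Put $D=\prod_{v\in S}(1+n\cO_v)$, so that $D^2=\prod_{v\in S}(1+2n\cO_v)$. Replace $g_v$ by the average of $\psi_v(-x)\tilde\pi_v(n(x))g_v$ over the lattice dual to $2n\cO_v$. This does not change the value of the Whittaker functional or the invariance under $m(D)$. Let $g\in\tilde\pi$ be the product of these vectors, the lowest weight vectors at infinity and the spherical vectors elsewhere. Then $g\neq0$, and (1), (2) and (5) hold.

Let $\theta(z)=\sum_{x\in\cO_F}e^{2\pi i\Tr(x^2z)}$. The product $g_\fb\theta$ has integral weight on a congruence subgroup. So it is a linear combination of forms whose coefficients are integers of a number field \cite{Rap78}. The formal series $\theta$ is invertible over $\bZ$. Hence the coefficients of $g_\fb$ generate a finitely generated abelian group. Multiplying $\fb$ by a totally positive element of $F\cap D$ only permutes the coefficients and multiplies them by units. There are finitely many classes of $\fb$ modulo such elements. So the valuations of the $c(\xi,\fb)$ attain a minimum, and we rescale $g$ to obtain (3).

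For (4), let $\varpi$ be a uniformizer at $\fl$ and put $q=\Nm\fl$. The double coset of $m(\varpi)$ has the representatives
\[
n(x)m(\varpi)\ \ (x\in\cO_\fl/\varpi^2),\qquad n(x/\varpi)\ \ (x\in(\cO_\fl/\varpi)^\times),\qquad m(\varpi^{-1}).
\]
The form $g$ is an eigenvector for the sum of suitable lifts of these elements, and the choice of lifts is invisible in $\bF$. Evaluating in the principal series shows that the eigenvalue is congruent to $q\alpha+(q-1)+q\alpha^{-1}$, hence to $a_\fl$. Now take the $\xi$-th coefficient at $m(b)$. The first family contributes $\bar c(\xi,\fb\fl)$, because $q^2$ is odd, and the last contributes $\bar c(\xi,\fb\fl^{-1})$. The second contributes $\bar c(\xi,\fb)$ times $\sum_x\psi_\fl(\xi b_\fl^2x/\varpi)$. This sum is $-1$ if $\fl\nmid\xi\fb^2$, and $q-1$ otherwise.
\end{proof}

\subsection{Root number $-1$}

For $e\in F_v^\times$, put $s_v(e)=w(\pi_v)\,w(\pi_v\otimes\epsilon_e)\,\epsilon_e(-1)$. This sign is $+1$ if $e$ is a square or $\pi_v$ is a principal series. It is $-1$ if $v$ is real and $e<0$. If $\pi_v$ is square-integrable, it is $-1$ for some $e$ \cite{Wal91}. For $e\in F^\times$ we have $\prod_vs_v(e)=w(\pi)w(\pi\otimes\epsilon_e)$. Weak approximation gives the following.

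\begin{lemma}\label{lem:sign}
If $[F:\bQ]$ is odd or $\pi$ is square-integrable at some finite place, then there is a totally negative $e\in F$ with $w(\pi\otimes\epsilon_e)=-w(\pi)$.
\end{lemma}

We also use \cite[Theorem B]{FH95}. Fix the square class of $\xi\in F^\times$ at a large set $S$ and at infinity; this fixes $w(\pi\otimes\epsilon_\xi)$. The theorem says that for infinitely many such square classes $\xi$, the order of $L(s,\pi\otimes\epsilon_\xi)$ at $\frac12$ is at most one.

\begin{proposition}\label{prop:odd}
If $w(\pi)=-1$, the representation $\bar\rho_\pi$ is irreducible and $\pi$ satisfies the Heegner condition, then there is an admissible triple for $\pi$.
\end{proposition}

\begin{proof}
\emph{Step 1: Heegner points.} By Lemma \ref{lem:sign} and \cite{FH95}, there is a totally negative $e$ such that $\pi_0=\pi\otimes\epsilon_e$ has $L(\frac12,\pi_0)\ne0$. Take a large $S$ outside which $e$ is a unit. Let $D=\prod_{v\in S}D_v$ with $D_v=1+4\varpi_v\cO_v$. The group $D_v$ consists of squares and does not contain $-1$. For $\xi\in\Xi$, let $K_\xi=F(\sqrt{e\xi})$. The $L$-function of $\pi_0$ over $K_\xi$ is $L(s,\pi_0)L(s,\pi\otimes\epsilon_\xi)$.

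The set $\Sigma=\{v:s_v(e)=-1\}$ has odd cardinality. It consists of the real places and a subset of $S$, and none of its places splits in $K_\xi$. Fix a real place $\tau$. Let $B$ be the quaternion algebra ramified at $\Sigma\setminus\{\tau\}$, let $V$ be its trace zero subspace, and let $\bG=B^\times/F^\times$. We identify $B_v$ with $M_2(F_v)$ for primes $v\notin S$, and put $L_v=\fsl_2(\cO_v)$. Let $\bA_f$ be the ring of finite adeles of $F$. For $U=\prod_vU_v$ with $U_v=\PGL_2(\cO_v)$ outside $S$, let $X_U/F$ be the proper Shimura curve whose complex points, apart from cusps, are $\bG(F)\backslash(\bC\setminus\mathbb R)\times\bG(\bA_f)/U$.

Let $E$ be the Hecke field of $\pi_0$, and let $\lambda$ be its prime above $2$ given by $\bC\cong\overline\bQ_2$. By \cite[Chapter 3]{YZZ13}, there is an abelian variety $\cA/F$ with an action of $\cO_E$ whose $\lambda$-adic Tate module is the Galois representation of $\pi_0$. The morphisms $X_U\to\cA$ normalized by the Hodge class give, after tensoring with $\bQ$ and letting $U$ vary, an irreducible $E[\bG(\bA_f)]$-module. Choose a nonzero vector $f:X_U\to\cA$ in it, with $U_v$ torsion-free for $v\in S$. After multiplying $f$ by an integer, it is a morphism with $T_\fl f=a_\fl(\pi_0)f$ for all $\fl\notin S$. Note that $a_\fl(\pi_0)=\pm a_\fl$.

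For $\xi\in\Xi$, choose $x_\xi\in V$ with $x_\xi^2=e\xi$. Let $T_\xi\subset\bG$ be its centralizer, and let $z_\xi$ be a fixed point of $T_\xi(F)$ in $\bC\setminus\mathbb R$. For a $U$-invariant $\bZ$-valued Schwartz function $\phi$ on $V(\bA_f)$, put
\[
y(\xi,\phi)=\sum_{h\in T_\xi(F)\backslash\bG(\bA_f)/U}\phi(h^{-1}x_\xi h)\,f([z_\xi,h]).
\]
This is an integral combination of the sums of $f([z_\xi,h])$ over single $T_\xi(\bA_f)$-orbits. It lies in $\cA(K_\xi)$ by the reciprocity law. The set $\Sigma$ is the one prescribed by the local root numbers of $\pi_0$ over $K_\xi$, and the translates of $f$ span the module above. So the Gross--Zagier formula \cite[Theorem 1.2]{YZZ13} gives
\begin{equation}\label{eq:GZ}
\ord_{s=1/2}L(s,\pi\otimes\epsilon_\xi)=1\iff\text{some orbit sum has infinite order}.
\end{equation}

\emph{Step 2: one point of infinite order.} By \cite{FH95}, the left side of \eqref{eq:GZ} holds for some $\xi_0\in\Xi$. The map $h\mapsto h^{-1}x_{\xi_0}h$ identifies $T_{\xi_0}(\bA_f)\backslash\bG(\bA_f)/U$ with the set of $U$-orbits on the adelic quadric $x^2=e\xi_0$. Let $\prod_vO_v$ be an orbit whose sum has infinite order.

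For $v\in S$, let $\phi_v$ be the characteristic function of the compact open set $D_vO_v$. This set meets the quadric exactly in $O_v$. For $v\notin S$, the orbit $O_v$ is the intersection of the quadric with $\varpi_v^jL_v\setminus\varpi_v^{j+1}L_v$ for some $j$, because a primitive element of $L_v$ is conjugate under $U_v$ to a companion matrix. For almost all $v$ it is the intersection with $L_v$. Put
\[
\phi_\fb=\bigotimes_{v\in S}\phi_v\otimes\bigotimes_{v\notin S}1_{\fb^{-1}L_v}.
\]
By inclusion and exclusion, $y_0=y(\xi_0,\phi_{\fb_0})$ has infinite order for some $\fb_0$. This remains true if we replace each $\phi_v$, $v\in S$, by a suitable one of the functions $\phi_v(x)\pm\phi_v(-x)$, and we do so. Finally, let $y_0'$ be the conjugate of $y_0$ over $F$, and choose $\varsigma=\pm1$ such that $y=y_0+\varsigma y_0'$ has infinite order.

\emph{Step 3: an auxiliary prime.} The point $y$ lies in $\cA'(F)$, where $\cA'$ is $\cA$ or its twist by $K_{\xi_0}$. Let $\mathcal T=T_\lambda\cA'$, and let $\kappa:G_F\to\mathcal T$ be a Kummer cocycle of $y$. Its class is not torsion. Let $F'=F(\cA[2^\infty],\sqrt e,\sqrt{\xi_0})$. By \cite{Bog80}, some central element of $\Gal(F'/F)$ acts on $\mathcal T$ as a scalar different from $1$. So $H^1(F'/F,\mathcal T\otimes\bQ)=0$, and $\kappa(G_{F'})\ne0$. By irreducibility, $\kappa(G_{F'})$ spans $\mathcal T\otimes\bQ$ over $E_\lambda$.

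Let $c\in G_F$ be a complex conjugation, and let $l:\mathcal T\to\cO_{E,\lambda}$ be a nonzero $c$-invariant linear form. For $\gamma\in G_{F'}$ we have $l(\kappa(c\gamma))=l(\kappa(c))+l(\kappa(\gamma))$. So we may choose $\gamma\in G_{F'}$ and $n$ with $l(\kappa(c\gamma))\notin\lambda^n$. Every $\sigma$ close enough to $c\gamma$ satisfies $l((\sigma-1)\mathcal T)\subset\lambda^n$ and $l(\kappa(\sigma))\notin\lambda^n$. Hence $\kappa(\sigma)\notin(\sigma-1)\mathcal T$.

Choose a prime $\fq\notin S$, prime to $\xi_0$ and $\fb_0$, whose Frobenius element is such a $\sigma$ and acts as $c$ on $\sqrt{-1}$, $\sqrt e$ and $\sqrt{\xi_0}$. Let $k_\fq$ be its residue field, and let $k_\fq'$ be the quadratic extension of $k_\fq$. Then $-1$ and $e$ are nonsquares in $k_\fq$, and $\xi_0$ is a square. The $\lambda$-primary part of $\cA'(k_\fq)$ is $\mathcal T/(\sigma-1)\mathcal T$, and the reduction $\tilde y$ of $y$ has component $\kappa(\sigma)\ne0$ in it. So there is an $\cO_E$-linear map
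\[
\mu:\cA(k_\fq')\to E_\lambda/\cO_{E,\lambda}\qquad\text{with}\qquad\mu(\tilde y)\ne0 .
\]

\emph{Step 4: the theta series.} Let $B'$ be the totally definite quaternion algebra ramified at $\Sigma\cup\{\fq\}$. Define $V'$ and $\bG'$ as before, and identify $B'$ with $B$ at the finite places other than $\fq$. Let $U_\fq'$ be the image in $\bG'(F_\fq)$ of the units of the maximal order. It has index two, and the other coset is represented by a uniformizer $\Pi$. Put $U'=U^\fq U'_\fq$. We use the following facts \cite[\S11]{Car86}, \cite[\S3]{CV05}. The curve $X_U$ has good reduction at $\fq$. Its supersingular locus is $\bG'(F)\backslash\bG'(\bA_f)/U'$, compatibly with change of $U^\fq$ and with the action of $\bG(\bA_f^\fq)$. Frobenius acts on this set by $\Pi$. A point with complex multiplication by a field in which $\fq$ is inert has supersingular reduction.

For a supersingular point $h$, let $\mathbf f(h)\in E_\lambda$ be a lift of $\mu(\tilde f(h))$, where $\tilde f$ is the reduction of $f$. Then
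\begin{equation}\label{eq:eigen}
T_\fl\,\mathbf f\equiv a_\fl(\pi_0)\,\mathbf f\pmod{\cO_{E,\lambda}}\qquad(\fl\notin S\cup\{\fq\}).
\end{equation}
Fix a square root $e'$ of $e$ in the residue field of $B_\fq'$. For $x\in V'_\fq$, let $\phi'_\fq(x)$ be $1$ if $x$ is integral with residue in $e'k_\fq^{\times2}$, be $\varsigma$ if $x$ is integral with residue in $-e'k_\fq^{\times2}$, and be $0$ otherwise. Then $\phi'_\fq(\Pi^{-1}x\Pi)=\phi_\fq'(-x)=\varsigma\phi'_\fq(x)$.

Put $S'=S\cup\{\fq\}$ and $D'=D\times\cO_\fq^{\times2}$. As $-1$ is a nonsquare at $\fq$, the corresponding set $\Xi'$ consists of the $\xi\in\Xi$ which lie in $\cO_\fq^{\times2}$. In particular $\xi_0\in\Xi'$. For $\fb$ prime to $S'$, let $\phi_\fb'$ be $\phi_\fb$ with its component at $\fq$ replaced by $\phi'_\fq$.

The ternary quadratic form $x^2/e$ on $V'$ is totally positive definite. Let $g$ be the theta lift of $\mathbf f$, formed with $\phi'_{\cO_F}$ and the Gaussian at infinity. It is holomorphic of parallel weight $3/2$. Its coefficients are $c(\xi,\fb)=u_\fb c_0(\xi,\fb)$, where $u_\fb$ is an eighth root of unity times $(\Nm\fb)^{-3/2}$ and
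\[
c_0(\xi,\fb)=\sum_{h\in\bG'(F)\backslash\bG'(\bA_f)/U'}\mathbf f(h)\sum_{x\in V',\ x^2=e\xi}\phi_\fb'(h^{-1}xh).
\]
No weights occur, because $\bG'(F)$ acts freely on $\bG'(\bA_f)/U'$. At each place of $S'$, the Schwartz function is even or odd, is invariant under $D'$, and is supported where $x^2/e\in D'^2$. This gives (1) and (2) for $(g,S',D')$.

\emph{Step 5: comparison with Heegner points.} We claim that for $\xi\in\Xi'$,
\begin{equation}\label{eq:compare}
c_0(\xi,\fb)\equiv\pm\mu\bigl((1+\varsigma\Frob_\fq)\,\tilde y(\xi,\phi_\fb)\bigr)\pmod{\cO_{E,\lambda}} .
\end{equation}
The element $x_\xi$ generates the ring of integers of the unramified quadratic extension of $F_\fq$. So there is exactly one coset $h_\fq U_\fq$ with $h_\fq^{-1}x_\xi h_\fq\in L_\fq$, and it is fixed by $T_\xi(F_\fq)$. In the limit over $U^\fq$, the point $[z_\xi,h_\fq]$ is therefore fixed by $T_\xi(F)\subset\bG(\bA_f^\fq)$. Its reduction is represented by some $\beta\in\bG'(\bA_f)$, and we may take $\beta_\fq=1$. By equivariance, $\beta T_\xi(F)\beta^{-1}\subset\bG'(F)$ away from $\fq$. Apply this to $1+x_\xi$ and compare reduced traces. We find that $x'=\beta x_\xi\beta^{-1}$ lies in $V'$, and that its centralizer in $\bG'(F)$ is $T'(F)=\beta T_\xi(F)\beta^{-1}$.

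All solutions of $x^2=e\xi$ in $V'$ are conjugate. Hence
\[
c_0(\xi,\fb)=\sum_{h\in T'(F)\backslash\bG'(\bA_f)/U'}\mathbf f(h)\phi_\fb'(h^{-1}x'h)=\phi'_\fq(x')\sum_{h}\phi^\fq_\fb(h^{-1}x_\xi h)\bigl(\mathbf f(\beta h)+\varsigma\,\mathbf f(\beta h\Pi)\bigr),
\]
where the last sum is over $T_\xi(F)\backslash\bG(\bA_f^\fq)/U^\fq$. Here $\phi_\fq'(x')=\pm1$, and $\beta h$ is the reduction of $[z_\xi,h_\fq h]$. This proves \eqref{eq:compare}.

\emph{Step 6: the remaining conditions.} The $c_0(\xi,\fb)$ have bounded denominators, since $\mathbf f$ takes finitely many values. By \eqref{eq:compare}, $c_0(\xi_0,\fb_0)$ is not integral. So (3) holds after we multiply $g$ by a \emph{positive} power of a uniformizer of $E_\lambda$.

Let $\fl\notin S'$, and let $x\in V_\fl$ with $x^2\in\cO_\fl$. Counting the lines stable under $x$ shows that the number of maximal orders adjacent to $M_2(\cO_\fl)$ which contain $x$ is
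\[
1_{\fl^{-1}L_\fl}(x)+\Bigl(\frac{x^2}{\fl}\Bigr)1_{L_\fl}(x)+\Nm\fl\cdot1_{\fl L_\fl}(x).
\]
The operator $T_\fl$ is self-adjoint. So \eqref{eq:eigen} gives, for $\xi\fb^2$ integral,
\[
c_0(\xi,\fb\fl)\pm1_{\fl\nmid\xi\fb^2}\,c_0(\xi,\fb)+\Nm\fl\cdot c_0(\xi,\fb\fl^{-1})\equiv a_\fl(\pi_0)\,c_0(\xi,\fb)\pmod{\cO_{E,\lambda}}.
\]
After the rescaling, this implies (4).

Finally, suppose that a rescaled coefficient is a unit. Then $c_0(\xi,\fb)$ is not integral. By \eqref{eq:compare}, the point $y(\xi,\phi_\fb)$ is not killed by any element of $\cO_E$ prime to $\lambda$. On the other hand, $\cA(K_\xi)[\lambda]=0$. Otherwise $\Gal(K_\xi/F)$, a group of order two, would fix a nonzero point of it, contrary to the irreducibility of $\bar\rho_\pi$. So $y(\xi,\phi_\fb)$ has infinite order, and (5) follows from \eqref{eq:GZ}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

By Propositions \ref{prop:even} and \ref{prop:odd}, each $\pi_i$ has an admissible triple $(g_i,S_i,D_i)$. Let $(R_i,\rho_i,\Lambda_i)$ be given by Proposition \ref{prop:Hecke}. We may assume that $Q$ is divisible by $8$ and by all primes below the $S_i$. For a squarefree integer $d>0$ prime to $Q$, put
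\[
t_i(d)=\prod_{\fl\mid d\cO_{F_i}}\tr\rho_i(\Frob_\fl).
\]
Suppose that $d$ is a square modulo $Q$. Then it is a square at every place of $S_i$. By weak approximation, $d=\xi a^2$ with $\xi\in\Xi_i$ and $a\in F_i^\times$. Applying \eqref{eq:coef} and (5) with $\fb=(a)$, we get
\begin{equation}\label{eq:crit}
\Lambda_i(t_i(d))\ne0\ \Longrightarrow\ \ord_{s=1/2}L(s,\pi_i\otimes\epsilon_d)=r_i .
\end{equation}

Let $\Omega$ be the Galois closure over $\bQ$ of the field generated by $\mu_Q$ and the fields cut out by the $\rho_i$. Put $G=\Gal(\Omega/\bQ)$ and $H_i=\Gal(\Omega/F_i)$. The irreducibility and Frobenius conditions are the hypotheses of Proposition \ref{prop:group}. Let $\gamma\in G_1$ be the element it provides, and let $\ell\nmid Q$ be a prime with Frobenius class $\gamma$. Then $\ell$ splits completely in each $F_i$, and $t_i(\ell)=T_i(\gamma)$. It is a square modulo $Q$ because $\gamma\in G^2$. By \eqref{eq:crit}, $d=\ell$ has the required property. Such primes have positive density, and they are silent.

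Fix one of them, $\ell$. Let $\cD\subset\bQ^\times/\bQ^{\times2}$ be the subgroup generated by the silent primes not dividing $Q$; we identify its elements with squarefree integers. By Wirsing's theorem \cite{Wir61} and the Chebotarev theorem, $\cD$ has $\asymp X/(\log X)^{1-\delta}$ elements up to $X$. The square of a unit of $R_i$ lies in $\bF^\times$. So $d\mapsto(d,t_1(d),\dots,t_m(d))$ defines a homomorphism
\[
\cD\to(\bZ/Q\bZ)^\times/(\bZ/Q\bZ)^{\times2}\times\prod_iR_i^\times/\bF^\times
\]
with finite image. Let $\cD_0$ be its kernel. By \eqref{eq:crit}, every element of $\ell\cD_0$ has the required property. Multiplication by a fixed element of $\cD$ changes size by a bounded factor. Therefore each of the finitely many cosets of $\cD_0$ has $\gg X/(\log X)^{1-\delta}$ elements up to $X$. \qed

\begin{example}
Let $\mathcal E$ be a modular elliptic curve over a totally real field $F$ of degree $n$, with $\mathcal E(F)[2]=0$. Let $q$ be an odd prime which splits completely in $F$. Suppose that $\mathcal E$ has multiplicative reduction with odd discriminant valuation at one prime above $q$, and good reduction at the others. Then inertia at $q$ acts as a transvection on one of the $n$ summands of the induced module, and trivially on the rest. Its conjugates generate $\SL_2(\bF_2)^n$, so all three conditions of Theorem \ref{main} hold. Hence $\mathcal E^{(d)}/F$ has analytic rank at most one for all $d$ in a set of rational primes of positive density.
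\end{example}

\section{Applications to Fermat curves and hyperelliptic curves}\label{sec:curves}

\subsection{Hecke characters of cyclotomic fields}

From now on $K=\bQ(\zeta_p)$ and $F$ is its real subfield. Let $\chi$ be as in Theorem \ref{main:Hecke}. Then $\chi_w(z)=(z/|z|)^{n_w}$ with $n_w$ odd. The automorphic induction $\pi_\chi$ of $\chi$ to $F$ is a Hilbert newform of weight $(|n_w|+1)_w$, and $L(s,\pi_\chi)=L(s,\chi)$. Up to semisimplification, $M(\pi_\chi)$ is induced from the reduction of the $2$-adic character of $G_K$ attached to $\chi|\cdot|^{1/2}$. The characters $\eta_A$ are trivial on $\bA_F^\times$, so all this also applies to $\chi\eta_A$.

Call an odd prime $q$ \emph{auxiliary} for $\chi$ if it is a primitive root modulo $p$, and is a $p$-th power in $\bQ_\ell$ for $\ell=p$ and for every $\ell$ below the conductor of $\chi$. In particular $\chi$ is unramified at $q$. By Dirichlet's theorem there are infinitely many auxiliary primes.

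\begin{lemma}\label{lem:aux}
Let $A$ be a product of integral powers of auxiliary primes, and let $P$ be the set of primes $q$ with $p\nmid\ord_q(A)$. Put $\pi=\pi_{\chi\eta_A}$.
\begin{enumerate}
\item[(i)] $w(\pi)=(-1)^{\#P}w(\pi_\chi)$.
\item[(ii)] If $q\in P$, then $\pi$ is supercuspidal at $q$ and $M(\pi)$ is irreducible. A generator of tame inertia at $q$ fixes no nonzero vector of $M(\pi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The character $\eta_A$ is trivial at infinity, at $p$, and above the rational primes below the conductor of $\chi$. At the other places outside $P$, both $\pi$ and $\pi_\chi$ are unramified. A prime $q\in P$ is inert in $K/\bQ$. There $\chi_q$ is the unramified quadratic character, while $\eta_{A,q}$ has order $p$ and conductor exponent one and is trivial on $F_q^\times$. Take an unramified additive character of $F_q$ and compose it with the trace. By \cite{FQ73}, the root number of $\eta_{A,q}$ is its value on an element of trace zero. This value has square $1$, so it equals $1$. The twist by $\chi_q$ multiplies the root number by $-1$. Hence $w(\pi_q)=-1$, which proves (i).

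On the inertia group at $q$, the $\Gal(K/\bQ)$-conjugates of $\chi\eta_A$ restrict to $\eta_A^u$ for $u\in\bF_p^\times$. These characters are distinct and nontrivial, and they remain so modulo $2$. Mackey's criterion now gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:Hecke}]
Let $q_1\neq q_2$ be auxiliary primes. By Lemma \ref{lem:aux}, the choices $A=q_1$ and $A=q_1q_2$ give opposite root numbers, and both satisfy the irreducibility condition. Inertia at $q_1$ lies in $G_K$, so the Frobenius condition follows from the Chebotarev theorem. If all $n_w=\pm1$, the Heegner condition holds too. Now apply Theorem \ref{main} with $m=1$.
\end{proof}

\begin{lemma}\label{lem:BSD}
Let $J/\bQ$ be an abelian variety of dimension $(p-1)/2$ with a Galois-equivariant action of $\bZ[\zeta_p]$, and let $L(s,J)=L(s-\frac12,\pi_\chi)$. Assume that $[F:\bQ]$ is odd or that $\pi_\chi$ is supercuspidal somewhere. If $r=\ord_{s=1}L(s,J)\le1$, then $J(\bQ)$ has rank $r$ and $\Sha(J/\bQ)$ is finite.
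\end{lemma}

\begin{proof}
Over $F$, the variety $J$ is isogenous to a power of the quotient $\cA$ of the Jacobian of a Shimura curve attached to $\pi_\chi$. Let $E$ be the Hecke field. By Lemma \ref{lem:sign} and \cite{FH95}, there is a CM extension $K'\neq K$ of $F$ over which the $L$-function of $\pi_\chi$ has a simple central zero. By \cite{YZZ13} and the Euler system theorem of \cite{Nek07}, the space $\cA(K')\otimes\bQ$ is one-dimensional over $E$, and $\Sha(\cA/K')$ is finite. Of $\cA$ and its twist by $K'$, the one with nonzero central value has finitely many $F$-points \cite[Theorem B]{Nek12}. Hence $J(F)\otimes\bQ$ has dimension $r$ over $F$, and $\Sha(J/F)$ is finite. The group $\Gal(F/\bQ)$ acts semilinearly on this space, so $J(\bQ)$ has rank $r$. The kernel of $\Sha(J/\bQ)\to\Sha(J/F)$ has finite exponent, so it is finite.
\end{proof}

\subsection{Fermat curves}

Let $\chi_j$, for $1\le j\le p-2$, be the unitary Jacobi sum character of the curve $y^p=x(1-x)^j$. It is unramified outside $p$ and satisfies the hypotheses of both parts of Theorem \ref{main:Hecke}. The Jacobian of $ax^p+by^p=1$ is isogenous over $\bQ$ to the product of the Jacobians $J_j$ of the curves $ab^jy^p=x(1-x)^j$. The Hecke character of $J_j$ is $\chi_j\eta_{ab^j}^{-1}$. For these facts see \cite{Wei52,GR78,Roh92}. Let $\pi_j$ be the corresponding Hilbert newform.

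\begin{proof}[Proof of Theorem \ref{main:Fermat}]
All primes chosen below are distinct and auxiliary for every $\chi_j$. Start with $(a,b)=(q_1,q_2)$. Given $j$, take two new primes $q',q''$ and replace $(a,b)$ by $(aq'^{\,p-j}q'',bq')$. This multiplies $ab^i$ by $q'^{\,p-j+i}q''$. By Lemma \ref{lem:aux}(i), it changes $w(\pi_j)$ and no other $w(\pi_i)$. So we can arrange that exactly $r$ of the root numbers are $-1$.

By Lemma \ref{lem:aux}(ii) at $q_1$, each $M(\pi_j)$ is irreducible, and the Frobenius and Heegner conditions hold. Suitable generators of tame inertia at $q_1$ and $q_2$ act on $M(\pi_j)$ with the pairs of eigenvalues $(\zeta_p^u,\zeta_p^{ju})$, $u\in\bF_p^\times$. These pairs determine $j$, so the $M(\pi_j)$ are pairwise non-isomorphic. The theorem follows from Theorem \ref{main} and from Lemma \ref{lem:BSD} applied to each $J_j^{(d)}$.
\end{proof}

\subsection{Hyperelliptic curves}

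The curve $y^2=x^p+B^2/4$ is isomorphic to $y^p=x(B-x)$, and its Hecke character is $\chi_1\eta_B^2$. The quadratic twist of $y^2=x^p+A$ by $A$ has this form. So the Hecke character $\chi$ of $y^2=x^p+A$ satisfies the hypotheses of both parts of Theorem \ref{main:Hecke}.

\begin{proof}[Proof of Theorem \ref{main:hyper}]
The Galois group of $x^p+A$ is $\bF_p\rtimes\bF_p^\times$. The module $J[2]$ is the sum zero part of the permutation module on the roots. Hence $J[2]\otimes\bF$ is induced from a nontrivial character of $\bF_p$, and it is irreducible. It has the same semisimplification as $M(\pi_\chi)$, so the two are isomorphic. The elements without nonzero fixed vectors are the $p$-cycles. They fix $K$, and their proportion is $\delta=1/p$.

If $p\equiv3\pmod4$, then $[F:\bQ]$ is odd. Otherwise the primes of $F$ above $q$ are inert in $K$. At such a prime, $\chi$ has order divisible by $p$ on the units, because its reduction cuts out $K(A^{1/p})$. So it differs from its conjugate $\chi^{-1}$, and $\pi_\chi$ is supercuspidal there. The first assertion now follows from Theorem \ref{main} and Lemma \ref{lem:BSD}.

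For the last assertion, take $A=2^{2p-2}B^2$ with $B=q_1$ or $B=q_1q_2$, where $q_1\ne q_2$ are auxiliary for $\chi_1$. Both choices satisfy the hypotheses, and their root numbers are opposite by Lemma \ref{lem:aux}(i).
\end{proof}

\end{document}
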